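\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{cleveref}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\HF}{\mathrm{H}\mathbb{F}_p}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\bG}{\overline{\Gamma}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
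\newtheorem{definition}{Definition}
\newtheorem{construction}{Construction}
\newtheorem{example}{Example}

\title{A polynomial bound for $v_n$-periodic homotopy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In the $v_1$-periodic Adams spectral sequence for the mod 2 Moore spectrum, only boundedly many classes survive in each stem. We prove an analogue at every height and every prime: for a finite spectrum of type $n$, the $v_n$-periodic part of the $d$th homotopy group has length $O(d^{n(n-1)/2})$. This is the growth rate suggested by the conjectures of Mahowald, Ravenel, and Shick. The Adams $E_2$-page gives only a superpolynomial bound.
\end{abstract}

\section{Introduction}
The homotopy groups of finite $p$-local spectra are organized into \emph{$v_n$-periodic families}. A finite spectrum $X$ of \emph{type $n$} has a $v_n$-self map \cite{HS}, and its $v_n$-periodic families make up the homotopy groups of the \emph{telescope} $v_n^{-1}X$. A basic question is how many of these families there are.

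At height 1 there are very few \cite{Mah81,Miller}. For the mod 2 Moore spectrum, the Adams spectral sequence collapses at $E_5$ above a line of slope $\frac15$, and the survivors lie in a band containing boundedly many classes in each stem. This was announced by Mahowald \cite{Mah70} and proved by Burklund, Hahn, and Senger \cite{BHS} and Chang \cite{Chang}.

At heights $n\ge2$ the telescope conjecture is false \cite{BHLS}, so $K(n)$-local calculations do not answer the question. Mahowald, Ravenel, and Shick \cite{MRS} studied the $v_n$-localized Adams spectral sequence of a Thom spectrum $y(n)$. Its $E_2$-page contains a polynomial algebra on classes $b_{i,j}$ in stem $2p^{j+1}(p^i-1)-2$, for $i>n$ and $0\le j<n$. This algebra has $\exp(\Theta(\log^2d))$ monomials below stem $d$. They conjectured differentials which kill $b_{i,j}^{p^{n-1-j}}$ and leave only about $d^{\binom n2}$ monomials; see also \cite[\S9]{BBBCX} and \cite[\S7]{Burklund}. To our knowledge, no polynomial upper bound for the periodic homotopy of a finite complex has appeared at any height $n\ge2$.

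We prove such a bound, with this exponent. Write $\ell$ for the length of an abelian group and $F^\bullet$ for the Adams filtration.

\begin{theorem}\label{main}
Let $p$ be any prime and let $X$ be a finite $p$-local spectrum of type $n\ge1$. There is a constant $C$ with the following properties.
\begin{enumerate}[(1)]
\item Whenever $s\ge\frac{d}{2p^{n+1}-2}+C$, we have
$$\ell(F^s\pi_dX)\le C\bigl(1+|d-(2p^n-2)s|\bigr)^{\binom n2}.$$
\item For all $d\ge1$, the image of $\pi_dX\to\pi_d(v_n^{-1}X)$ has length at most $Cd^{\binom n2}$.
\end{enumerate}
\end{theorem}

For $n=1$ the exponent is 0, and we recover the boundedness described above. We prove no matching lower bound. That the growth is unbounded for $n\ge2$ is announced in \cite[\S1.5]{BHLS}.

The idea of finding the differentials in a triple loop space is due to \cite{MRS}, and rests on Tamaki's calculation of the Morava $K$-theory of $\Omega^3S^{2m+1}$ (see \cite{RavLoop}). The difficulty is to move infinitely many of these differentials to a single finite complex without interference from shorter ones. We do so in a modified Adams spectral sequence. The main new steps are a correction of the map from the triple loop space to the sphere (\Cref{comparison}) and an approximation of $k(n)$ by finite complexes that is uniform in $i$ (\Cref{module}).

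\subsection{Organization of this paper}
\Cref{background} recalls synthetic spectra, constructs our modified Adams spectral sequences, and defines the growth bounds in terms of which we work. \Cref{mainsection} states and proves a stronger version of \Cref{main}. Its first three subsections supply the finite complexes, the differentials, and the comparison map, and the fourth combines them.

\subsection{Notation}
All spectra are $p$-local, and $H_*$ has $\F$ coefficients. We put $q=2p^n-2$ and $q'=2p^{n+1}-2$. The dual Steenrod algebra $\cA_*$ has conjugate Milnor generators $t_i$ in degree $2p^i-2$ and $e_i$ in degree $2p^i-1$, with $t_i=e_{i-1}^2$ if $p=2$. We put $\cP_*=\F[t_1,t_2,\ldots]$. The Milnor primitives are $Q_i$, and $P^a$ means $\mathrm{Sq}^{2a}$ if $p=2$. We write $H^*(\Gamma;M)$ for $\mathrm{Cotor}_\Gamma(\F,M)$, $\mathrm E[-]$ for an exterior algebra, and $\doteq$ for equality up to a nonzero scalar. Bidegrees are always (stem, filtration).

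\section{Background}\label{background}
\subsection{Synthetic spectra}
We use the following properties of the category $\mathrm{Syn}$ of $\HF$-synthetic spectra. See \cite{Pst}, \cite[\S9, Appendix A]{BHS}, and \cite[Appendix C]{BHS2}.

\begin{theorem}[Pstr\k{a}gowski; Burklund--Hahn--Senger]\label{syn}
The category $\mathrm{Syn}$ is stable and presentably symmetric monoidal, with unit $\one$. It receives a symmetric monoidal functor $\nu$ from spectra that preserves filtered colimits.
\begin{enumerate}[(1)]
\item The compact objects $\Sph^{d,s}=\Sigma^{-s}\nu\Sph^{d+s}$ generate $\mathrm{Syn}$. There is a map $\tau:\Sph^{0,-1}\to\one$, coming from a symmetric monoidal action of filtered spectra, and $\tau^{-1}\nu$ is the identity. If $Z$ is finite and torsion, then $\nu Z$ is $\tau$-complete and $F^s\pi_dZ$ is the image of $\pi_{d,s}\nu Z$.
\item There is a t-structure whose heart is the category of $\cA_*$-comodules, and $\nu Z/\tau=H_*Z$. The cofiber $C\tau^r$ is the $(r-1)$-truncation of $\one$, and so is a commutative algebra. Truncated $C\tau$-modules form the homologically bounded above derived category of comodules.
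\item If $Z'\to Z\to Z''$ is a cofiber sequence, then the cofiber of $\nu Z/\nu Z'\to\nu Z''$ is a $C\tau$-module. It vanishes if $H_*Z'\to H_*Z$ is injective.
\end{enumerate}
\end{theorem}

A synthetic spectrum $Z$ has a $\tau$-Bockstein spectral sequence $E_r(Z)$, with $E_1(Z)=\pi_{*,*}(Z/\tau)$ and $d_r$ of bidegree $(-1,r+1)$. It is compatible with pairings, products, and filtered colimits. A map $Z\to Z'/\tau^r$ induces a map of spectral sequences through $E_r$. From the exact couple we have an injection
\begin{equation}\label{couple}
\tau^{r-1}\pi_{d,s}Z\big/\tau^{r}\pi_{d,s+1}Z\hookrightarrow E_r^{d,s}(Z).
\end{equation}

\subsection{Blow-ups}
We will add a second filtration to the Adams filtration, in the spirit of \cite{Miller}.

\begin{construction}
For a tower $T=(T^0\leftarrow T^1\leftarrow\cdots)$ in $\mathrm{Syn}$, its \emph{blow-up} $\Bl(T)$ is the colimit of
$$T^0\leftarrow T^1\xrightarrow{\tau}\Sigma^{0,1}T^1\leftarrow\Sigma^{0,1}T^2\xrightarrow{\tau}\Sigma^{0,2}T^2\leftarrow\cdots.$$
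This is base change along the action of filtered spectra. It is therefore symmetric monoidal for Day convolution, and is left adjoint to the functor sending $Z$ to its $\tau$-adic tower. We have
$$\tau^{-1}\Bl(T)=\tau^{-1}T^0,\qquad \Bl(T)/\tau=\bigoplus_{\sigma\ge0}\Sigma^{0,\sigma}\gr^\sigma T/\tau.$$
The differential $d_1$ is the sum of the $d_1$ of the layers and the boundary maps $\gr^\sigma T\to\Sigma\gr^{\sigma+1}T$.
\end{construction}

\begin{construction}
The functor $T\mapsto(T^0\to\gr^0T)$, from $\mathbb E_1$-algebras in towers to maps of $\mathbb E_1$-algebras, has a left adjoint. It sends a map $D\to D'$ with fiber $J$ to the \emph{adic tower}, whose terms are $J^{\otimes_D\sigma}$. (This is clear for a projection of tensor algebras, and follows in general by sifted colimits.) We write $\Bl(D\to D')$ for the blow-up of this tower. By the two adjunctions, an $\mathbb E_1$-map $\Bl(D\to D')\to Z$ is the same as a map of arrows of $\mathbb E_1$-algebras
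\begin{equation}\label{universal}
(D\to D')\longrightarrow(Z\to Z/\tau).
\end{equation}
\end{construction}

\begin{example}
Fix $\mathbb E_1$-structures on $BP$ and on connective Morava $K$-theory $k(n)$. For a spectrum $Z$, put
$$Z^\flat=\nu Z\otimes\Bl(\one\to\nu BP),\qquad Z^\sharp=\nu Z\otimes\Bl(\one\to\nu k(n)).$$
The unital map $BP\to k(n)$ gives maps $\nu Z\to Z^\flat\to Z^\sharp$, which become equivalences after inverting $\tau$. We will compute with $Z^\sharp$ and use $Z^\flat$ for convergence.
\end{example}

\subsection{Growth bounds}
Call $d-qs$ the \emph{depth} of the bidegree $(d,s)$, so that $v_n$ has depth 0. The following notion takes the place of the banded vanishing lines of \cite{BHS}.

\begin{definition}
A synthetic spectrum $Z$ has a \emph{growth bound} with parameters $(e,c,r)$ if there is a constant $C$ such that
$$\ell(\tau^r\pi_{d,s}Z)\le C(1+|d-qs|)^e\qquad\text{whenever }s\ge d/q'+c.$$
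We allow $c=-\infty$.
\end{definition}

Like vanishing lines \cite{HPS}, \cite[Proposition 13.11]{BHS}, growth bounds pass through cofiber sequences.

\begin{lemma}\label{generic}
Let $Z'\to Z\to Z''$ be a cofiber sequence. If $Z'$ and $Z''$ have growth bounds $(e,c',r')$ and $(e,c'',r'')$, then $Z$ has a growth bound $(e,\max(c'+r'',c''),r'+r'')$.
\end{lemma}

\begin{proof}
If $z$ is in the kernel of $\pi_{d,s}Z\to\tau^{r''}\pi_{d,s}Z''$, then $\tau^{r''}z$ lifts to $Z'$. Hence
$$\ell(\tau^{r'+r''}\pi_{d,s}Z)\le\ell(\tau^{r''}\pi_{d,s}Z'')+\ell(\tau^{r'}\pi_{d,s-r''}Z').\qedhere$$
\end{proof}

\section{A growth bound for type $n$ spectra}\label{mainsection}
We will deduce \Cref{main} from the following statement, which says that the bound already holds at a finite page.

\begin{theorem}\label{strong}
Let $X$ be finite of type $n$. For some $c$ and $r$, the synthetic spectrum $X^\flat$ has a growth bound $(\binom n2,c,r)$, and $LX^\flat$ has a growth bound $(\binom n2,-\infty,r)$.
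\end{theorem}

Here $L$ is the synthetic telescopic localization defined below. Throughout, we put
$$\rho=4p^{n-1}-1,$$
and we say that a class \emph{survives} if it is a $d_r$-cycle for all $r<\rho$.

\subsection{Test complexes}
Let $\cH(Z)$ be the homology of $H_*Z$ with respect to $Q_n$, and let $K=\F[v_n^{\pm1}]$ with $v_n$ in bidegree $(q,1)$. Then
$$E_1(v_n^{-1}\nu k(n)\otimes\nu Z)=K\otimes\cH(Z).$$
Call $Z$ \emph{regular} if this spectral sequence has no differentials. Spectra with even homology are regular. So are tensor products of regular spectra and duals of finite regular spectra.

The groups $\cH(Z)$ are comodules over the Hopf algebra
$$\Gamma=\cH(k(n))=\mathcal B_*/(t_1^{p^n},t_2^{p^n},\ldots),$$
where $\mathcal B_*\subset\cA_*$ is generated by $\cP_*$ and $e_0,\ldots,e_{n-1}$. The spectrum $k(n)$ is regular, because the $t_i$ come from $BP$ and these $e_i$ are too low to support differentials. The cofiber of its unit is then regular. Its skeleta $Y$ are also regular, since $\cH(Y)\to\Gamma$ is injective in the degrees where a differential could land.

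For $m\ge n$, let $\Gamma_m\subset\Gamma$ be the finite sub-Hopf algebra generated by $e_0,\ldots,e_{n-1}$ and $t_1,\ldots,t_m$. The quotient is primitively generated:
$$\bG_m=\bigotimes_{i>m}\F[t_i]/(t_i^{p^n}).$$
Change of rings gives $H^*(\Gamma;\Gamma_m\otimes M)=H^*(\bG_m;M)$.

The next lemma is a variant of J.~Smith's construction \cite[Appendix C]{Rav}.

\begin{lemma}\label{steinberg}
For each $m\ge1$ there is a nonzero finite spectrum $S_m$ with even homology such that $H_*S_m$ is a comodule over $\F[t_1,\ldots,t_m]$ and is cofree over $\F[t_1,\ldots,t_m]/(t_i^{p^m})$.
\end{lemma}

\begin{proof}
Let $U=\widetilde H_*\mathbb{CP}^{N}$ with $N=p^m$. The coaction embeds $\operatorname{Spec}\F[t_1,\ldots,t_m]$ as a closed subgroup of $SL(U)$. Consider the Steinberg module, of highest weight $(p^m-1)(N-1,\ldots,1,0)$. It is a tilting module and is injective over the $m$th Frobenius kernel of $SL(U)$ \cite[II.10.2, II.E]{Jantzen}. It is therefore injective over every closed subgroup of that kernel.

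A tilting module whose highest weight is a $p$-regular partition of $a$ is a summand of $U^{\otimes a}$, cut out by an idempotent of $\F[\Sigma_a]$ \cite[\S11]{Mathieu}. Our partition has distinct parts, so this applies. The idempotent lifts to $\mathbb Z_{(p)}[\Sigma_a]$ because $\mathbb Q$ is a splitting field for $\Sigma_a$. Let $S_m$ be the corresponding summand of $(\Sigma^\infty\mathbb{CP}^N)^{\otimes a}$.
\end{proof}

By \cite[Chapter 6]{Rav} (see also \cite{HS}), there is a regular finite spectrum $V_0$ of type $n$ whose homology is free over $\mathrm E[Q_0,\ldots,Q_{n-1}]$ and has trivial $Q_n$-action. Moreover, it has a self map $v:\Sigma^{aq,a}\nu V_0\to\nu V_0$ whose class in $\Ext$ restricts to $v_n^a$ over $\mathrm E[Q_n]$.

Since $Q_{i+1}=[P^{p^i},Q_i]$, all $Q_i$ with $i\ge n$ act trivially on $H_*V_0$. Hence $H_*(V_0\otimes BP)$ is a finite sum of shifts of $\mathcal B_*$, and
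$$W=\Ext_{\cA_*}(\F,H_*(V_0\otimes BP))$$
is finite free over $\F[v_n,v_{n+1},\ldots]$. The matrix of $v-v_n^a$ on $W$ has entries in $(v_{n+1},v_{n+2},\ldots)$, so it is nilpotent for degree reasons. Replacing $v$ by a power, we may assume that it acts on $W$ as $v_n^a$.

\begin{definition}
Put $V=V_0\otimes S_{n+2}$. A \emph{test complex} is a spectrum $G=V\otimes S$, where $S$ is nonzero and finite with even homology. Let $L$ be the finite localization of $\mathrm{Syn}$ away from the bigraded suspensions of $\nu V/v$. It is smashing.
\end{definition}

Test complexes are regular of type $n$. For large $m$, the comodule $H_*(V\otimes S_m)$ is a cofree $\Gamma_m$-comodule. Indeed, its coaction lands in $\Gamma_m$, the first factor is free over $\mathrm E[Q_0,\ldots,Q_{n-1}]$, and the second is cofree over the sub-Hopf algebra generated by the $t_i$.

\begin{lemma}\label{test}
Let $G$ be a test complex.
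\begin{enumerate}[(1)]
\item We have $L\nu G=v^{-1}\nu G$ and $L\nu k(n)=v_n^{-1}\nu k(n)$. If $X$ is finite of type $n$, then $\tau^{-1}L\nu X=v_n^{-1}X$.
\item If $Z$ is regular, then $E_2(LZ^\sharp)=K\otimes H^*(\Gamma;\cH(Z))$, with $H^\sigma$ in filtration $2\sigma$.
\item The map $E_2(G^\flat)\to E_2(LG^\sharp)$ is an isomorphism above a line of slope $1/q'$.
\item For each $d$, we have $\pi_{d,s}G^\flat=0$ for $s\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $G=V_0\otimes S$, where $S$ has $S_{n+2}$ as a factor. Then $H^*S$ is free over the algebra generated by $P^1,P^p,\ldots,P^{p^{n+1}}$ in the dual of $\cP_*$. This subalgebra contains everything in degrees at most $2q'$. Each syzygy of $H^*S$ is again free over it, so connectivity increases by more than $2q'$ at each step of a minimal resolution. Thus
\begin{equation}\label{slope}
H^\sigma(\cP_*;H_*S)\text{ lies in stems at least }2q'\sigma-O(1).
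\end{equation}

(1) Tensoring this resolution with $H_*V_0$ bounds $E_1(\nu G)$ by $W\otimes H^*(\cP_*;H_*S)$, and bounds $E_1(\nu G/v)$ by the same expression with $W/v_n^a$ in place of $W$. So $\nu G$ and $\nu G/v$ have vanishing lines of slopes $1/q$ and $1/q'$. The tensor product of $\nu G$ with the dual of $\nu V/v$ is in the thick subcategory generated by the suspensions of $\nu V/v$, so it also has a vanishing line of slope $1/q'$. Inverting $v$ kills it. Hence $v^{-1}\nu G$ is $L$-local, and it equals $L\nu G$.

The object $v_n^{-1}\nu k(n)$ is $L$-local because $v$ acts invertibly on its tensor product with $\nu V$. The object $\nu k(n)/v_n=\nu\HF$ is $L$-acyclic, being a retract of a suspension of $\nu\HF\otimes\nu V/v$. This identifies $L\nu k(n)$. The last claim holds because $V/v$ has type $n+1$.

(2) By regularity, the layers of the localized tower have no differentials of their own. So $(E_1,d_1)$ is the cobar complex, as in the Margolis--Adams spectral sequence of \cite{Palmieri}.

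(3) The Hurewicz map
$$v_n^{-1}\Ext_{\cA_*}(\F,\mathcal B_*)=K[v_{n+1},v_{n+2},\ldots]\to K\otimes\mathcal B_*$$
sends the classes $v_{n+i}/v_n$ to the $p^n$th powers of polynomial generators of $\cP_*$. It is therefore an isomorphism onto the primitives of the cofree $\Gamma$-comodule $K\otimes\mathcal B_*$. The homology of each layer $G\otimes BP\otimes\overline{BP}^{\otimes\sigma}$ is a sum of shifts of $\mathcal B_*$. It follows that these layers have no differentials, and that $E_1(LG^\flat)$ is the complex of primitives in a cofree resolution of $K\otimes H_*G$. Thus $E_2(LG^\flat)\cong E_2(LG^\sharp)$.

The complex $E_1(G^\flat)$ is the cobar complex of $\cP_*$ with coefficients in $W\otimes H_*S$, and localization inverts $v_n$ on $W$. The module $v_n^{-1}W/W$ lies below a line of slope $1/q'$. Filtering it by degree and using (\ref{slope}) proves the claim.

(4) The $\sigma$th term of the adic tower of $\one\to\nu BP$ is of finite type, with cells in stems at least $\sigma$. So its blow-up has finitely many cells below any given stem, and we apply the vanishing line for $\nu G$.
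\end{proof}

We can make invariant classes survive by enlarging a test complex.

\begin{lemma}\label{survive}
Let $Z$ be regular and let $z\in K\otimes H^0(\Gamma;\cH(\End(V)\otimes Z))$. There is a nonzero finite $S$ with even homology such that the image of $z$ in $E_2(L(\End(V\otimes S)\otimes Z)^\sharp)$ survives.
\end{lemma}

\begin{proof}
Take the colimit of these spectral sequences over $S=S_n\otimes S_{n+1}\otimes\cdots\otimes S_m$. Any cohomology class of $\Gamma$ is defined over $\Gamma_m$, with finite coefficients, for all large $m$. If it has positive cohomological degree, then it dies after tensoring with $\End(S_m)$, because $H_*(V\otimes S_m)$ is cofree over $\Gamma_m$. So the colimit $E_2$-page is concentrated in $H^0$. The map $\Sph^\sharp\to\nu k(n)$ embeds it in a spectral sequence which has no differentials, by regularity. Thus $z$ survives in the colimit, and hence at a finite stage.
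\end{proof}

\subsection{The triple loop space}
Let $A=\bigoplus_wA_w$ be the free $\mathbb E_3$-ring on a class $x$ of degree 0 and weight 1, augmented by $x\mapsto0$. Its bar construction $B=\Sph\otimes_A\Sph=\Sigma^\infty_+\Omega^2S^3$ is the free $\mathbb E_2$-ring on a class of degree 1. The assignment $x\mapsto x\otimes1+1\otimes x$ defines a graded $\mathbb E_3$-map $\Delta:A\to A\otimes A$. The \emph{codegree} of a class of weight $w$ and degree $d$ is $2w-d$.

We recall the homology of these rings from \cite[III]{CLM}. The algebra $H_*B$ has primitive generators $x_i$ ($i\ge0$) and $y_i$ ($i\ge1$), of weight $p^i$ and of codegrees 1 and 2. The algebra $H_*A$ has the following primitive generators.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
class & weight & codegree & cobar degree\\
\hline
$u_i$ ($i\ge0$) & $p^i$ & $2$ & 1\\
$h_{i,j}$ ($i\ge1$, $j\ge0$) & $p^{i+j}$ & $2p^j+1$ & 1\\
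$b_{i,j}$ ($i\ge1$, $j\ge0$) & $p^{i+j+1}$ & $2p^{j+1}+2$ & 2\\
\hline
\end{tabular}
\end{center}
For odd $p$ both algebras are free graded commutative. For $p=2$ they are polynomial, subject to $y_i=x_{i-1}^2$ and $b_{i,j}=h_{i,j}^2$. The cobar spectral sequence from $H^*(H_*B;\F)$ to $H_*A$ collapses, with $u_i=[x_i]$ and $h_{i,j}=[y_i^{p^j}]$. We have $Q_jx_i\doteq y_{i-j}^{p^j}$ for $j<i$, and $Q_j$ kills the other generators of $H_*B$. The Nishida relations give
$$Q_0h_{i,j+1}\doteq b_{i,j},\qquad P^1b_{i,j+1}\doteq b_{i,j}^p.$$

\begin{lemma}\label{milnor}
If $j<n<i+j$, then $Q_nh_{i,j}\doteq b_{i+j-n,n-1-j}^{p^j}$.
\end{lemma}

\begin{proof}
Steenrod operations preserve primitives, and the primitives of odd codegree are spanned by the $h$'s. Comparing with $H_*B$ gives $Q_au_l\doteq h_{l-a,a}$ for $a<l$. Put $i'=i+j-n$. Since $Q_n$ and $Q_j$ anticommute, $Q_nh_{i,j}\doteq Q_jh_{i',n}$. For $a<n$ we have $P^{p^a}h_{i',n}=0$, as no $h$ has the right codegree. The formula $Q_{a+1}=[P^{p^a},Q_a]$ and the Cartan formula now give $Q_ah_{i',n}\doteq b_{i',n-1-a}^{p^a}$ by induction on $a<n$.
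\end{proof}

For a map $D\to D'$ of $\mathbb E_2$-rings, the Amitsur complex is a cosimplicial $\mathbb E_1$-ring. So
$$\mathrm T(D\to D')=\Tot\nu\bigl(D'^{\otimes_D(\bullet+1)}\bigr)$$
is an $\mathbb E_1$-algebra in $\mathrm{Syn}$, natural in the arrow. For graded rings we form it weight by weight. Put
$$\tA=\mathrm T(A\to\Sph),\qquad\hA=\Bl(\tA\to\one).$$
Then $\tA$ is the cobar construction on the coalgebra $\nu B$. Each $\hA_w$ is a finite extension of the objects $\Sigma^{-\sigma,2\sigma}\nu(\overline B^{\otimes\sigma})_w$. The map $\Delta$ induces multiplicative coproducts on $\tA$, on its adic tower, and on $\hA$.

Let $\Lambda=\cH(B)$. As a coalgebra,
$$\Lambda=\mathrm E[x_0,\ldots,x_n]\otimes\bigotimes_{i\ge1}\F[y_i]/(y_i^{p^n}).$$
Its primitives have codegree at most $2p^{n-1}$. Since differentials and coactions preserve primitives, $B$ is regular and the coaction on $\Lambda$ lands in $\Gamma_m$ for large $m$. Put
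$$\cE_r=E_r(L\nu k(n)\otimes\hA).$$
This is a spectral sequence of Hopf algebras over $K$. Its page $\cE_2=K\otimes H^*(\Lambda;\F)$ has generators $u_0,\ldots,u_n$ and $h_{i,j},b_{i,j}$ with $j<n$. They are primitive for reasons of weight and cobar degree (or as squares of primitives). Their filtration is twice their cobar degree.

The following is Tamaki's pattern of differentials. We include a proof in our grading, valid at all primes.

\begin{proposition}\label{tamaki}
The differentials $d_r$, $r\ge2$, in $\cE_r$ are generated under the Leibniz rule by
$$d_{4p^j-2}(h_{i,j})\doteq v_n\,b_{i+j-n,n-1-j}^{p^j}\qquad(j<n<i+j).$$
\end{proposition}

\begin{proof}
Assume this for the pages before $\cE_r$. Those differentials are Koszul differentials on regular sequences. So $\cE_r$ is a tensor product of monogenic Hopf algebras on the remaining generators, and its primitives are spanned by $p$-power powers of these. A differential preserves weight and raises codegree by 1, and $v_n$ has codegree $-q$.

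A differential on $u_i$ or $b_{i,j}$ would have to involve some $v_n^kh_{i',j'}$. Filtration forces $k\ge1$, and then codegree forces $2p^{j'}+1\ge q+3$. This is impossible for $j'<n$.

Next suppose $d_r(h_{i,j})$ involves $v_n^ku_{i'}^{p^a}$ or $v_n^kb_{i',j'}^{p^a}$. Put $e=a+j'+1$ in the second case. Codegree and filtration give, respectively,
\begin{align*}
p^a&=p^j+1+k(p^n-1), & r&=k+2p^a-3,\\
p^a+p^e&=p^j+1+k(p^n-1), & r&=k+4p^a-3.
\end{align*}
All solutions with $k\le0$ have $r\le1$, so $k\ge1$. Then $a>n$ in the first case and $e\ge n$ in the second. Either way the weight exceeds $p^n$, so $i+j>n$. We may assume $r\le4p^j-2$, since we are about to show that $h_{i,j}$ does not last longer. This excludes the first case and gives $a\le j$ in the second. Now $0\le e-n\le a\le j<n$, and
$$p^a+p^{e-n}\equiv p^j+1\pmod{p^n-1}.$$
Both sides lie between 2 and $2p^{n-1}$, so they are equal. Hence $e=n$, $a=j$, and $k=1$. This is the stated differential.

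It remains to show that this differential is nonzero. Put $r=4p^j-2$ and $w=p^{i+j}$, and let $d$ be the stem of $h=h_{i,j}$. Suppose $d_rh=0$. Then $h$ lifts to $\pi_{d,2}(v_n^{-1}\nu k(n)\otimes\hA_w/\tau^{r+1})$. The cofiber of $\nu k(n)\to v_n^{-1}\nu k(n)$ is built from the objects $\Sigma^{-aq,-a}\nu\HF$ with $a\ge1$, while $\hA_w$ has cells only in stems at most $2w-2<d+q$. So our class lifts to $\nu k(n)\otimes\hA_w/\tau^{r+1}$. Its image
$$\xi\in\pi_{d,2}(\nu\HF\otimes\hA_w/\tau^{r+1})$$
is killed by $Q_n$.

A cobar word of degree $\sigma$ has codegree at least $2\sigma$. Thus $\pi_{d-1,s}(\nu\HF\otimes\hA_w)=0$ for $s>2p^j+2$, and in particular for $s=r+4$. So $\xi$ lifts to $\nu\HF\otimes\hA_w$, where $Q_n\xi$ is divisible by $\tau^{r+1}$. Inverting $\tau$, we find a class $h+\delta\in H_*A$, with $\delta$ decomposable, such that $Q_n(h+\delta)$ has cobar filtration greater than $2p^j$.

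Write $b=b_{i+j-n,n-1-j}$. By \Cref{milnor}, the monomial $b^{p^j}$ must then occur in $Q_n\delta$. But $Q_n$ sends each generator to a primitive of codegree at least $2p^n+1$, and a primitive monomial properly dividing $b^{p^j}$ has codegree at most $(2p^n+2p^j)/p<2p^n+1$. This is a contradiction.
\end{proof}

\subsection{A comparison map}
Let $\Omega\Lambda$ be the cobar complex of $\Lambda$, a differential graded algebra in $\Gamma$-comodules. For a comodule $M$, define the hypercohomology
$$\HH(M)=K\otimes H^*(\Gamma;M\otimes\Omega\Lambda).$$
As in \Cref{test}(2), we have $E_2(LZ^\sharp\otimes\hA)=\HH(\cH(Z))$ for regular $Z$. Change of rings gives $\HH(\Gamma)=\cE_2$ and, for large $m$,
$$\HH(\Gamma_m)=H^*(\bG_m;\F)\otimes\cE_2.$$
Let $\iota:\cE_2\to\HH(\Gamma_m)$ be the inclusion of the second factor. It is a ring map. Let $\Lambda_m\subset\Lambda$ be the sub-Hopf algebra generated by the $y_i$ with $i>m$.

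Suppose $R$ is an $\mathbb E_1$-ring whose homology is polynomial on finitely many classes of positive even degree, and $\widehat\psi:\hA\to R^\sharp/\tau^\rho$ is an $\mathbb E_1$-map. Applying $E_1(L\nu k(n)\otimes-)$ gives a map of differential graded algebras in $\Gamma$-comodules
\begin{equation}\label{dga}
K\otimes\Omega\Lambda\to K\otimes H_*R\otimes\mathcal R,
\end{equation}
where $\mathcal R$ is the cobar resolution of $\F$ over $\Gamma$. This induces natural multiplicative maps
$$\widehat\psi_*:\HH(M)\to K\otimes H^*(\Gamma;M\otimes H_*R).$$
For $M=\cH(Z)$ with $Z$ regular, $\widehat\psi_*$ underlies a map of spectral sequences through $E_\rho$,
$$E_r(LZ^\sharp\otimes\hA)\to E_r(LZ^\sharp\otimes R^\sharp)\cong E_r(L(Z\otimes R)^\sharp)\qquad(r\ge2).$$
For $M=\Gamma_m$ with $m$ large, its target is $K\otimes H^*(\bG_m;\F)\otimes H_*R$.

\begin{proposition}\label{comparison}
There exist $R$ and $\widehat\psi$ as above such that, for all large $m$, the composite of $\widehat\psi_*\iota$ with the augmentation of $H_*R$ restricts to an isomorphism
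$$K\otimes H^*(\Lambda_m;\F)\to K\otimes H^*(\bG_m;\F).$$
\end{proposition}

The natural starting point is the map $A\to\Sph$ sending $x$ to $p$, as in \cite{MRS} and in the work of Hill, Lawson, and Ravenel \cite{RavTalk}. It sends $u_n$ to $v_n$, which prevents it from extending over the blow-up. We subtract a second map which has the same effect on $u_n$ and no effect on the $h_{i,j}$. We construct this second map only modulo a power of $\tau$, which is all we need.

\begin{proof}
Put $r=\rho+2$. Let $\one[u]$ be the free $\mathbb E_1$-algebra on a class of bidegree $(q,1)$ and weight $p^n$. The quotient $H_*B\to\mathrm E[x_n]$ is a map of Hopf algebras in comodules. On cobar constructions it gives an $\mathbb E_1$-map
$$\epsilon_0:\tA\to\one[u]/\tau,$$
compatible with coproducts, where $u$ is primitive.

\emph{Step 1: The map to the sphere.} The assignment $x\mapsto p$ and a nullhomotopy of $p$ in $\HF$ give a map of arrows $(A\to\Sph)\to(\Sph\to\HF)$. Applying $\mathrm T$ and reducing modulo $\tau^r$, we get an $\mathbb E_1$-map $\phi:\tA\to C\tau^r$.

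Modulo $\tau$, this is the totalization of a map of cosimplicial comodule algebras $H_*B^{\otimes\bullet}\to\cA_*^{\otimes(\bullet+1)}$. A primitive $z\in H_*B$ is a 1-cocycle, so it maps to $1\otimes\kappa z-\kappa z\otimes1$. Here $\kappa:H_*B\to\cA_*$ is the algebra map obtained by applying the counit to the first factor. The Hopkins--Mahowald theorem \cite[\S4]{MNN} says that $\kappa$ is an isomorphism.

Base change to $\nu k(n)/\tau$ restricts comodules along $\cA_*\to\mathrm E[e_n]$. For degree reasons, the resulting map $H_*B^{\otimes\bullet}\to\mathrm E[e_n]^{\otimes(\bullet+1)}$ kills every generator other than $x_n$. So the composite of $\phi$ with the unit of $\nu k(n)/\tau$ factors through $\epsilon_0$ as an $\mathbb E_1$-map, with $u\mapsto\lambda v_n$ for some $\lambda\in\F$.

\emph{Step 2: The correction.} The twofold bar construction on $A$ is $\bigoplus_w\Sph^{2w}$. Hence $A$ has a graded $\mathbb E_2$-cell structure with one cell of weight $w$ and dimension $2w-2$ for each $w\ge1$. Let $MU[u]$ be the graded $\mathbb E_2$-ring $MU\otimes\Sph[u]$, with $u$ of degree $q$ and weight $p^n$ \cite[\S3.4]{Lurie}. Its homotopy is even, so there is a graded $\mathbb E_2$-map $A\to MU[u]$ sending the cell of weight $p^n$ to $u$. Applying $\mathrm T$ gives $\tA\to\nu MU\otimes\one[u]$. The class $x_n$ suspends to the class of this cell, and the other generators of $H_*B$ map to zero for reasons of weight and degree. After rescaling $u$, the reduction modulo $\tau$ is therefore $\epsilon_0$ followed by the unit of $MU$.

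Write $MU=\colim X(k)$, where $X(k)$ is the Thom spectrum over $\Omega SU(k)$. We claim that the space of graded $\mathbb E_1$-maps
$$\tA\to\nu X(k)\otimes\one[u]/\tau^r$$
commutes with this colimit. As an $\mathbb E_1$-algebra, $\tA$ is built by attaching the compact object $\Sigma^{-1}\nu B_w$ in each weight $w\ge1$. This object has cells in filtration 1, so the obstructions to existence and uniqueness of an extension lie in filtrations at most 2. The target vanishes in weight $w$ unless $w=ap^n$, and then its homotopy lies in filtrations greater than $a-r$. So only finitely many weights matter, independently of $k$, and the claim follows.

The same holds with $r$ replaced by 1. For some $k\ge p^n$ we thus obtain an $\mathbb E_1$-map
$$\epsilon:\tA\to\nu X(k)\otimes\one[u]/\tau^r$$
whose reduction modulo $\tau$ is $\epsilon_0$ followed by the unit.

\emph{Step 3: Extension over the blow-up.} Put $R=X(k)\otimes X(k)$. Choose a class $v_n\in\pi_{q,1}\nu X(k)$ that maps to $v_n$ in $\nu k(n)$. Sending $u$ to $-\lambda v_n$ in the second factor turns $\epsilon$ into a map $\epsilon':\tA\to\nu R/\tau^r$. Define the $\mathbb E_1$-map
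$$\psi:\tA\xrightarrow{\Delta}\tA\otimes\tA\xrightarrow{\phi\otimes\epsilon'}C\tau^r\otimes\nu R/\tau^r\to\nu R/\tau^r.$$
By Steps 1 and 2, its composite to $\nu(k(n)\otimes R)/\tau$ factors through $\epsilon_0$, with $u$ going to $\lambda$ times the difference of the two classes named $v_n$. These classes agree, since bidegree $(q,1)$ of $\F[v_n]\otimes H_*R$ is one-dimensional and they have the same image in $\nu k(n)/\tau$. As $\one[u]$ is free, the composite factors through the augmentation. This gives the first of the following maps of arrows:
\begin{align*}
(\tA\to\one)&\longrightarrow\bigl(\nu R/\tau^r\to\nu(k(n)\otimes R)/\tau\bigr)\\
&\longrightarrow\bigl(R^\sharp/\tau^r\to R^\sharp/\tau\bigr)\longrightarrow\bigl(R^\sharp/\tau^\rho\to R^\sharp/\tau^\rho\otimes C\tau\bigr).
\end{align*}
The second is the inclusion of $\gr^0$. The third exists because $C\tau^\rho\otimes C\tau$ is $(\rho+1)$-truncated, so that it receives a unique commutative algebra map from $C\tau^{\rho+2}$. By (\ref{universal}) we obtain $\widehat\psi:\hA\to R^\sharp/\tau^\rho$.

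\emph{Step 4: The effect on $E_2$.} Take $m$ large enough that $\bG_m$ coacts trivially on $\Lambda$ and $H_*R$. Augmenting $H_*R$ in (\ref{dga}) and passing to $\bG_m$ gives a map of differential graded algebras $K\otimes\Omega\Lambda_m\to K\otimes\Omega\bG_m$, which induces the map in the statement. A generator $[z]$ has filtration 2 and odd stem. Its image involves no negative powers of $v_n$, since $\widehat\psi$ is defined before localization. So the image has the form $[\theta z]$, and $\theta:\Lambda_m\to\bG_m$ is a map of coalgebras. The two sides have the same Poincar\'e series. It therefore suffices to show that $\theta$ is injective on primitives, that is, $\theta(y_i^{p^j})\ne0$ for $i>m$ and $j<n$.

Let $\Pi\subset H_*B$ be the subcomodule spanned by all the $y_i^{p^j}$. It consists of 1-cocycles, so it defines a map $\Sigma^{-1}\Pi\to\tA/\tau$. On $\Pi$, the coproduct is the sum of the two inclusions and $\epsilon_0$ vanishes. So $\psi$ and $\phi$ restrict to the same class in $\Ext^1_{\cA_*}(\Pi,H_*R)$, namely the coboundary of $\kappa:\Pi\to\cA_*/\F$. The comodule $\F+\kappa\Pi$ is even, so it lies in $\cP_*\subset H_*k(n)$.

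The first map of arrows in Step 3 lifts this class to a comodule map
$$g:\Pi\to H_*R\otimes(H_*k(n)/\F).$$
By construction of $\widehat\psi$, its component from $\gr^1$ to $\gr^1$ is induced by this lift. (That component has $(-1)$-truncated target, so the reductions modulo $\tau^r$ do not affect it.) Hence $\theta(y_i^{p^j})$ is the image of $g(y_i^{p^j})$ in $\bG_m$.

Since $g$ and $\kappa$ have the same coboundary, their difference lifts to a comodule map $\Pi\to H_*R\otimes H_*k(n)$. The induced map of $\bG_m$-comodules $\Pi\to\bG_m$ is zero, because $\Pi$ vanishes in degree 0. So $\theta(y_i^{p^j})$ is the image of $\kappa(y_i)^{p^j}$. As $\kappa$ is an isomorphism, $\kappa(y_i)$ is indecomposable in $\cP_*$. Its image in $\bG_m$ is also primitive, and so is a nonzero multiple of $t_i$. Thus $\theta(y_i^{p^j})\doteq t_i^{p^j}\neq0$.
\end{proof}

\subsection{Proof of \Cref{main}}
We now move the differentials of \Cref{tamaki} to a finite complex.

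\begin{proposition}\label{module}
There are a test complex $G$ and an integer $m$ such that $E_r(LG^\sharp)$, for $2\le r\le\rho$, is a spectral sequence of modules over $\cE_r$, and $E_2(LG^\sharp)$ is finitely presented over $K\otimes H^*(\Lambda_m;\F)$.
\end{proposition}

\begin{proof}
\emph{Step 1: A uniform estimate.} The groups $\HH(M)$ are graded by total cohomological degree $\sigma$, filtration $s$, codegree $c$, and weight $w$. The exponent of $v_n$ is $s-2\sigma$. From the table of generators, $H^a(\Lambda;\F)$ lies in codegrees between $2a$ and $(p^n+1)a$, whatever the weight. The hypercohomology spectral sequence therefore shows:
\begin{itemize}
\item[$(*)$] For fixed $(\sigma,s,c)$, a sufficiently connected map $M\to M'$ of bounded below comodules induces an isomorphism $\HH(M)\to\HH(M')$ in these degrees, in all weights at once.
\end{itemize}

\emph{Step 2: From $k(n)$ to a skeleton.} For a regular $Z$, let $T_w(Z)$ be the weight $w$ part of the tensor product of $L\nu Z$ with the adic towers of $\one\to\nu k(n)$ and $\tA\to\one$. Its blow-up is $LZ^\sharp\otimes\hA_w$. We take the product over weights \emph{before} blowing up:
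$$\Phi(Z)=\Bl\Bigl(\prod_w\Sigma^{-2w,0}T_w(Z)\Bigr).$$
Then
$$E_2^{-c,s}(\Phi(Z))=\bigoplus_\sigma\prod_w\HH^{\sigma,s,c,w}(\cH(Z)),$$
and there is a natural map $\Phi(Z)\to\prod_w\Sigma^{-2w,0}LZ^\sharp\otimes\hA_w$.

For $Z=k(n)$ this map is an isomorphism on $E_2$. Indeed, a nonzero class of $\HH(\Gamma)=\cE_2$ has $c\ge2\sigma-(s-2\sigma)q$, so only finitely many $\sigma$ occur for given $(s,c)$. Thus $E_r(\Phi(k(n)))$ is the product over weights of $\cE_r$ for all $r\ge2$. For each $j$, the sequences $(h_{i,j})_i$ and $(b_{i,j})_i$ are single classes in this spectral sequence. So \Cref{tamaki}, through $E_\rho$, amounts to finitely many statements about finitely many classes.

By $(*)$, the map $\colim_Y\Phi(Y)\to\Phi(k(n))$, where $Y$ runs over the skeleta of $k(n)$, is an isomorphism on $E_2$. It is then an isomorphism on all later pages. Our finitely many statements therefore hold in $\Phi(Y)$ for some $Y$.

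Projecting to each weight, we obtain lifts to $E_2(LY^\sharp\otimes\hA)$ of all the generators $u_i,h_{i,j},b_{i,j}$ and of the targets of their differentials. Through $E_\rho$, these lifts have the same differentials as in $\cE_r$. Together they have components in only finitely many degrees $(\sigma,s,c)$.

\emph{Step 3: From the skeleton to a test complex.} Take $R$ and $\widehat\psi$ from \Cref{comparison}. Choose $m$ so large that this proposition applies, that $H_*(V\otimes S_m)$ is cofree over $\Gamma_m$, and that $\cH(Y)\to\Gamma$ lands in $\Gamma_m$. By $(*)$, we may also assume that $\HH(\Gamma_m)\to\HH(\Gamma)$ is an isomorphism in the finitely many degrees from Step 2. The chosen lift of any class $z$ then maps to $\iota(z)$ in $\HH(\Gamma_m)$.

Write $H_*(V\otimes S_m)$ as a sum of shifts of $\Gamma_m$. Multiplication gives a map of comodule algebras $\Gamma_m\to H_*\End(V\otimes S_m)$. By \Cref{survive}, there is a test complex $G=V\otimes S_m\otimes S$ for which the following finitely many classes survive:
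\begin{enumerate}[(a)]
\item the classes $v_n^{\pm1}$, for $\End(G)$;
\item the comodule map $\cH(Y)\to\Gamma_m\to H_*\End(G)$, as a class for $DY\otimes\End(G)$;
\item the images of the polynomial generators of $H^0(\Gamma;\Gamma_m\otimes H_*R)\cong H_*R$, for $\End(G)\otimes R$.
\end{enumerate}
Pairing with (b) carries the differentials of Step 2 to $L\End(G)^\sharp\otimes\hA$. So the ring map
$$\cE_2\xrightarrow{\iota}\HH(\Gamma_m)\to E_2(L\End(G)^\sharp\otimes\hA)$$
respects the differentials on all generators, including $v_n^{\pm1}$ by (a). Each $\cE_r$ is generated by those generators that remain, so this is a map of spectral sequences through $E_\rho$. Composing with $\widehat\psi_*$ gives a multiplicative map
$$\cE_r\to E_r(L(\End(G)\otimes R)^\sharp)\qquad(2\le r\le\rho).$$
Hence $\cE_r$ acts on $E_r(L(G\otimes R)^\sharp)$.

\emph{Step 4: Removing $R$.} We have $H_*G=\Gamma_m\otimes N$ for a finite comodule $N$, so
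$$E_2(LG^\sharp)=K\otimes H^*(\bG_m;N),\qquad E_2(L(G\otimes R)^\sharp)=E_2(LG^\sharp)\otimes H_*R.$$
By (c), the second formula persists through $E_\rho$. The actions of $\cE_r$ and $H_*R$ commute, since on $E_2$ both factor through the graded commutative ring $K\otimes H^*(\bG_m;\F)\otimes H_*R$. So the action of $\cE_r$ descends to $E_r(LG^\sharp)$, which is the quotient by the augmentation ideal of $H_*R$.

Only finitely many $t_i$ occur in the coaction on $N$. Thus $H^*(\bG_m;N)$ is extended from a finitely generated module over the cohomology of finitely many tensor factors of $\bG_m$, which is a noetherian ring. It is therefore finitely presented over $H^*(\bG_m;\F)$. \Cref{comparison} finishes the proof.
\end{proof}

\begin{proof}[Proof of \Cref{strong}]
Take $G$ and $m$ from \Cref{module}. For $a\ge m$, let $\cD_r^a\subset\cE_r$ be the $K$-subalgebra generated by the $b_{i,j}$ with $i>a$ and the remaining $h_{i,j}$ with $i+j>a+n$. By \Cref{tamaki} it is closed under $d_r$, its homology is $\cD_{r+1}^a$, and
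$$\cD_\rho^a=K\otimes\bigotimes_{i>a}\bigotimes_{j=0}^{n-1}\F[b_{i,j}]/\bigl(b_{i,j}^{p^{n-1-j}}\bigr).$$

We claim that for each $2\le r\le\rho$ there are an integer $a$ and a finitely generated module $M$ over $K[b_{i,j}:m<i\le a]$ such that multiplication gives
\begin{equation}\label{split}
\cD_r^a\otimes_KM\cong E_r(LG^\sharp).
\end{equation}
For $r=2$, finite presentation shows that $E_2(LG^\sharp)=H^*(\Lambda_a;\F)\otimes M_0$ for some $a$ and some such finitely generated $M_0$. Since $K\otimes H^*(\Lambda_a;\F)$ is finite free over $\cD_2^a$, the claim follows.

Suppose (\ref{split}) holds for $r$ and $a$. It then holds for any $a'>a$, with $M$ replaced by $M'=\cD'M$. Here $\cD'$ is spanned by the products of a monomial in the $b_{i,j}$ with $a<i\le a'$ and a square-free monomial in the remaining $h_{i,j}$ with $a+n<i+j\le a'+n$. The differentials on the generators of $M$ involve only finitely many monomials of $\cD_r^a$. For large $a'$, multiplication by each of these preserves $\cD'$, and then $M'$ is a subcomplex. The K\"unneth formula gives
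$$E_{r+1}(LG^\sharp)\cong\cD_{r+1}^{a'}\otimes_KH(M').$$
The module $H(M')$ is finitely generated because the ring is noetherian. This proves the claim.

When $r=\rho$, every $b_{i,j}$ acts nilpotently, so $M$ has finite rank over $K$. After increasing $a$, each $b_{i,j}$ with $i>a$ has depth at least $p^i$. Each $i$ contributes
$$\prod_{j=0}^{n-1}p^{n-1-j}=p^{\binom n2}$$
monomials to $\cD_\rho^a$. So for $D\ge1$, at most $D^{\binom n2}$ monomials have depth at most $D$. A generator over $K$ contributes at most one dimension to each stem, so
$$\sum_{s'\ge s}\dim E_\rho^{d,s'}(LG^\sharp)\le C(1+|d-qs|)^{\binom n2}$$
for some $C$ and all $(d,s)$.

By \Cref{test}(3), the same estimate holds for $E_\rho(G^\flat)$ above a line of slope $1/q'$. By (\ref{couple}) and \Cref{test}(4), $G^\flat$ then has a growth bound $(\binom n2,c,\rho-1)$ for some $c$. The map $v$ preserves depth, and its iterates move any bidegree above this line. Since $LG^\flat=v^{-1}G^\flat$, it follows that $LG^\flat$ has a growth bound $(\binom n2,-\infty,\rho-1)$.

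So the theorem holds for $G$. Every $C\tau$-module has a growth bound $(\binom n2,-\infty,1)$. By \Cref{generic} and \Cref{syn}(3), the finite spectra satisfying the conclusion of the theorem therefore form a thick subcategory. It contains the type $n$ spectrum $G$, so it contains every type $n$ spectrum by the thick subcategory theorem \cite{HS}.
\end{proof}

\begin{proof}[Proof of \Cref{main}]
The map $\pi_{d,s}\nu X\to\pi_dX$ has image $F^s\pi_dX$ and factors through $\tau^r\pi_{d,s}X^\flat$ for every $r$. This gives (1). The map $\pi_{d,0}\nu X\to\pi_dX$ is surjective, and by \Cref{test}(1) its composite to $\pi_d(v_n^{-1}X)$ factors through $\tau^r\pi_{d,0}LX^\flat$. This gives (2).
\end{proof}

\subsection{The number of periodic families}
Finally, we answer the question from the introduction in terms of the stem in which a family first appears.

\begin{corollary}
Let $X$ be finite of type $n$, with $v_n$-self map $f$. The graded $\mathbb Z[f^{\pm1}]$-submodule of $\pi_*(v_n^{-1}X)$ generated by the image of $\pi_{\le N}X$ has length $O(N^{\binom n2})$.
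\end{corollary}

\begin{proof}
Its length is the sum of the lengths of its parts in the degrees $d$ with $N-|f|<d\le N$. In such a degree it equals the image of $\pi_dX$, so \Cref{main}(2) applies.
\end{proof}

\end{document}
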